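\documentclass[a4paper,11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{example*}{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Resp}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}

\begin{document}
\title{Almost surely non-differentiable drift dependence of chaotic random attractors in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that linear response fails almost surely for a class of chaotic, dissipative random diffeomorphisms of the plane. Under any non-zero change of drift, the sample measure is not H\"older continuous with any exponent above $D/2$, where $D\in(1,2)$ is the Lyapunov dimension. The proof isolates the contributions of tangencies between stable and unstable curves, and uses a Littlewood--Offord inequality to show that they do not cancel. Since $D$ can be arbitrarily close to $2$, the result rules out, for these systems, the threshold $1/2$ on the stable dimension that Ruelle proposed for linear response.
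\end{abstract}

\section{Introduction}

A dynamical system has \emph{linear response} if its long-term statistics are differentiable functions of its parameters. Noise helps: Koltai, Lie and Plonka \cite{KLP} proved that the noise-averaged Perron--Frobenius and Koopman operators of an elliptic diffusion, and their simple isolated eigenvalues, are Fr\'echet differentiable in the drift. They also showed that this is false in the $L^2$ operator norm for deterministic dynamics, and pointed out that other spaces might restore it. This paper concerns the situation in between, where the noise is present but is not averaged out. A fixed realization gives a deterministic sequence of maps $f_k$, whose statistics at time $0$ are described by the \emph{sample measure} $\mu_0$. Let $\mu_0^\eps$ be the sample measure for the same realization after a drift $\eps\gamma$ has been added at every step. For the planar systems of Section~\ref{sec:pre}, with Lyapunov exponents $\lambda_1>0>\lambda_1+\lambda_2$, we show in Theorem~\ref{thm:main} that almost surely
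\begin{equation}\label{eq:intro}
\limsup_{\eps\to0}\frac{|\mu_0^\eps(\varphi)-\mu_0(\varphi)|}{\eps^{\beta}}=\infty\quad\text{for all }\beta>\frac D2,
\qquad D:=1+\frac{\lambda_1}{|\lambda_2|}<2 .
\end{equation}
Here $\gamma$ is any non-zero drift, and $\varphi$ is any $C^1$ observable whose gradient is non-zero almost everywhere, such as a coordinate. Since a single smooth observable detects the failure, no choice of a space of distributions can repair it.

Sample measures model systems that experience only one forcing history, such as the climate \cite{CSG}. Our main motivation, however, is a basic question of response theory: does linear response survive the loss of uniform hyperbolicity? Ruelle proved it for hyperbolic attractors \cite{Ru97}. In two non-rigorous studies \cite{Ru11,Ru18} he proposed that it should persist in the presence of stable--unstable tangencies once the stable dimension $d_s$ exceeds $1/2$ (or, in the later paper, perhaps $3/2$). In the plane $d_s$ corresponds to $\lambda_1/|\lambda_2|=D-1$; see \cite{LY2} for the dimension formula for random maps. In our class this number takes every value in $(0,1)$. Thus no threshold below $1$ is valid for typical realizations of these systems. The next example shows that averaging can hide the phenomenon completely.

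\begin{example*}[Constant drift]
In our model, $f_k(\xi)-\kappa\xi$ has a law that does not depend on $\xi$, for a constant $\kappa\in(0,1)$. A single particle therefore follows a linear autoregression. If $\gamma\equiv v$ is constant, the averaged measure $\E\mu_0^\eps$ is the translate of $\E\mu_0$ by $\eps\kappa v/(1-\kappa)$. Nevertheless, the curve $\eps\mapsto\mu_0^\eps(\varphi)$ almost surely has unbounded variation on every interval (Section~\ref{sec:cons}).
\end{example*}

Response after averaging is well understood in great generality \cite{HM,KLP}. Response along a fixed realization has been proved for random maps close to an Anosov map \cite{DS}, for certain partially hyperbolic systems \cite{CN}, for maps that expand on average \cite{DGS}, for intermittent maps \cite{DGTS}, and for sequences with uniform loss of memory \cite{GL}. None of these results covers stable--unstable tangencies. On the negative side, fractional response is known for deterministic unimodal maps \cite{BBS}, which have no stable direction. We are not aware of an earlier almost sure result on the response of smooth invertible random systems with tangencies.

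The heuristic behind \eqref{eq:intro} starts from Ruelle's picture of folds. At resolution $\eps$, the attractor consists of about $\eps^{-d_s}$ strands, each of mass $\eps^{d_s}$. A strand tangent to a future stable curve is folded, and a displacement of size $\eps$ changes the fate of a fraction $\sqrt\eps$ of its mass. One fold thus contributes $\eps^{d_s+1/2}$, which is negligible compared with $\eps$ when $d_s>1/2$. But $\eps^{-d_s}$ folds with unrelated signs contribute $\eps^{D/2}$. The difficulty is to exclude cancellation for a typical realization. We do so by expanding the response in the signs of the small-scale part of the noise. Each coefficient is the response of a thin signed measure which is positive in its outermost layer, and a fold can be made to meet only this layer. The iterated use of Erd\H{o}s's inequality \cite{Er} follows the theory of polynomial anti-concentration \cite{CTV,RV}. The estimates for curves are finite-time versions of standard Pesin theory, and Lemma~\ref{lem:srb} is a weak form of the SRB property of sample measures \cite{LY1,BY}.

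Several questions are not settled here. We prove nothing about autonomous maps, and we do not claim that the exponent $D/2$ is attained. The proof uses that the noise is isotropic, as in \cite{LJ}, that it has full support, and that it has a power-law component at small scales. This component may be arbitrarily small in $C^r$ for any prescribed finite $r$, and the exponent in \eqref{eq:intro} does not depend on $r$. Noise with finitely many modes is not covered.

Section~\ref{sec:pre} introduces the model and the auxiliary results. Section~\ref{sec:strand} estimates the response of one strand. Section~\ref{sec:main} adds up the strands and proves the main theorem, and Section~\ref{sec:cons} draws two consequences. The auxiliary results are proved in the appendix.

\section{Prerequisites from random dynamics}\label{sec:pre}

\paragraph{Random maps.}
Fix $\kappa\in(0,1)$ and $\alpha\ge3$. Step $k\in\mathbb Z$ consists of a map $g_k=\kappa G_k+\zeta_k$ of $\R^2$, followed by a sequence of small \emph{kicks}. Here $\zeta_k$ is a centred Gaussian vector whose covariance is a positive multiple of the identity, and $G_k$ is a random orientation-preserving $C^2$ diffeomorphism.

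To define the kicks, fix a smooth function $\chi$ with values in $[0,1]$, supported in the open unit square and equal to $1$ on the concentric square of side $0.9$. For $j\ge j_0$, take a square grid of mesh $2^{-j}$ with uniformly distributed orientation and offset, and let $u$ be the unit vector along its first axis. Give each cell $B$ a fair sign $s_B$ and a rescaled copy $\chi_B$ of $\chi$, and set
\[
E_{k,j}(\xi)=\xi+s_B\,2^{-\alpha j}\chi_B(\xi)\,u\qquad(\xi\in B).
\]
The concentric squares in $B$ of relative side $0.9$ and $0.8$ are its \emph{plateau} and its \emph{core}. We take $j_0$ so large that every composition of consecutive kicks is a diffeomorphism which, like its inverse, is within $1/2$ of the identity in $C^2$. Each kick preserves its cells. Finally,
\[
f_k=\cdots\circ E_{k,j_0+1}\circ E_{k,j_0}\circ g_k .
\]
The composition of kicks converges in $C^r$ for every integer $r<\alpha$. All ingredients are independent, and their laws do not depend on $k$.

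\begin{assumption}\label{ass}
The following conditions hold.
\begin{itemize}
\item[(A1)] The law of $G_0$ is invariant under conjugation by rotations and translations.
\item[(A2)] Let $N_k\ge1$ bound $G_k-\id$ and the first and second derivatives of $G_k^{\pm1}$ on $\R^2$. Then $\E N_0^p<\infty$ for some $p>0$.
\item[(A3)] The law of $G_0$ has full support in the group of orientation-preserving $C^2$ diffeomorphisms, with the topology of locally uniform $C^2$ convergence.
\item[(A4)] For a unit vector $e$, the numbers $\lambda_1,\lambda_2$ given by $\lambda_1=\E\log|Df_0(0)e|$ and $\lambda_1+\lambda_2=\E\log\det Df_0(0)$ satisfy $\lambda_1>0>\lambda_1+\lambda_2$.
\end{itemize}
\end{assumption}

\begin{remark}\label{rem:hom}
We call the $g_k$ and $E_{k,j}$ \emph{factors}. For each factor $F$, the law of $F(\xi+\cdot)-F(\xi)$ does not depend on $\xi$ and is invariant under conjugation by rotations. For a kick, this holds jointly with the position of $\xi$ in its cell and the vector $s_Bu$. Along the orbit of a fixed point, these data are therefore independent for different factors. In particular, the stretching rates of a tangent vector in successive steps are i.i.d., and $\lambda_1,\lambda_2$ are the Lyapunov exponents.

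By (A3) and independence, $f_k$ also has full support. By a finite covering argument, the probability that $f_k$ or $\kappa G_k$ is $C^2$-close to a target map on a given ball is bounded below, uniformly over compact sets of targets. Examples satisfying Assumption~\ref{ass} are given in Section~\ref{sec:cons}.
\end{remark}

\paragraph{Sample measures.}
Fix a bounded $C^1$ vector field $\gamma\not\equiv0$ with bounded derivative. For small $\eps\ge0$, put $f_k^\eps=f_k\circ(\id+\eps\gamma)$. Then
\begin{equation}\label{eq:confine}
|f_k^\eps(\xi)|\le\kappa|\xi|+b_k,\qquad b_k=N_k+|\zeta_k|+C .
\end{equation}
By \eqref{eq:confine} and the Gaussian term, the one-point chain has a unique stationary law $\rho^\eps$, which has a density bounded below on compact sets. By martingale convergence, the weak limit
\[
\mu_k^\eps=\lim_{n\to\infty}(f_k^\eps\circ\cdots\circ f_{k-n}^\eps)_*\rho^\eps
\]
exists almost surely. It satisfies $\mu^\eps_k=(f^\eps_k)_*\mu^\eps_{k-1}$, and it is supported in the ball about $0$ of radius $\sum_{i\ge0}\kappa^ib_{k-i}<\infty$. We write $\mu_k=\mu_k^0$. Throughout, $\varphi\in C^1(\R^2)$ is an observable with $\nabla\varphi\ne0$ Lebesgue almost everywhere.

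\paragraph{Key auxiliary results.}
A \emph{cut} is a position between factors. A \emph{block} $\Phi$ of length $n$ is the composition of the factors between two cuts, where exactly $n$ of these factors are maps $g_k$. Inserting $\id+\eps\gamma$ before each $g_k$ gives $\Phi^\eps$. For a point $z$ and a unit vector $e$, we write
\[
a=|D\Phi(z)e|,\qquad d=\det D\Phi(z)/a .
\]
Lemmas~\ref{lem:ld}--\ref{lem:srb} are proved in the appendix.

\begin{lemma}\label{lem:ld}
There is $C_0\ge\lambda_1$ with the following property, where $M_n:=e^{C_0n}$. For every small $\delta>0$ there is $c>0$ such that, for large $n$, $|z|\le e^{\delta n}$ and $|e|=1$, a block of length $n$ is \emph{good} with probability at least $1-e^{-cn}$. This means:
\begin{itemize}
\item[(B1)] the first and second derivatives of $\Phi^{\pm1}$ are bounded by $M_n$, and $|\Phi^\eps-\Phi|\le M_n\eps$;
\item[(B2)] $|\log a-\lambda_1n|\le\delta n$ and $|\log d-\lambda_2n|\le\delta n$;
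\item[(B3)] $|\Phi(z)|\le e^{\delta n/2}$.
\end{itemize}
With the same probability and for any $z$, the block is \emph{good backwards}: (B1) holds, and (B2) holds for $\Phi^{-1}$ at $\Phi(z)$ with $(-\lambda_2,-\lambda_1)$ in place of $(\lambda_1,\lambda_2)$.
\end{lemma}

Put $\vartheta=\lambda_1/(2C_0)$ and $\tau=\vartheta/(200\alpha)$. These constants do not depend on $\delta$, which we always take small compared with them and with $|\log\kappa|$ and $1/C_0$. In either direction of time, a good block has $a\ge M_n^\vartheta$ and $d\le M_n^{-\vartheta}$.

The \emph{descending sequence} from $n$ to a large $n_0$ is obtained by iterating $n\mapsto\max(\lceil(1-\tau)n\rceil,n_0)$ until $n_0$ is reached. Its terms are distinct, and their sum is at most $3n/\tau$.

An \emph{$n$-graph at $z$} is a curve $y=p(x)$, $x\in\R$, in orthonormal coordinates centred at $z$, with $p(0)=p'(0)=0$ and $|p''|\le M_n^5$. The \emph{height} of a point is $H=y-p(x)$.

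\begin{lemma}\label{lem:graph}
Let $\Gamma$ be an $n$-graph at $z$ with tangent $e$, and let $M=M_n$ be large. Suppose that the first and second derivatives of $\Phi^{\pm1}$ are bounded by $M$, and that $a\ge M^\vartheta$ and $d\le M^{-\vartheta}$. Then there is a graph $\Gamma'$ at $\Phi(z)$, with second derivative at most $M^{5-\vartheta}$, which contains the image of the arc $|x|\le M^{-20}$ of $\Gamma$. This image covers the range $|x'|\le aM^{-20}/2$. For $|\xi-z|\le M^{-30}$,
\begin{equation}\label{eq:graph}
H'(\Phi\xi)=d\,H(\xi)\big(1+O(M^{-1})\big),\qquad
|x'(\Phi\xi)-a\,x(\xi)|\le\frac aM|x(\xi)|+M|H(\xi)| .
\end{equation}
The above arc, and every $C^1$ graph of slope at most $M^{-3}$ in $B(z,M^{-30})$, is mapped to a graph of slope at most $M^{-3-\vartheta}$, with $dx'/dx=a(1+O(M^{-1}))$.
\end{lemma}

A \emph{sheaf} of mass $m$ over $[-w,w]$ is a mixture, of total mass $m$, of lifts of the uniform probability on $[-w,w]$ to $C^1$ graphs.

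\begin{lemma}\label{lem:srb}
There are $r,w,m_0>0$ such that, for each $k$ and $\eps$, the following holds with probability at least $1/4$. The measures $\mu_k$ and $\mu_k^\eps$ are supported in $B(0,r)$. In one of finitely many orthonormal coordinate systems centred in $B(0,r)$, the measure $\mu_k$ dominates a sheaf of mass $m_0$ over $[-w,w]$ with slopes at most $1$.
\end{lemma}

\begin{lemma}\label{lem:LO}
Let $s_1,s_2,\dots$ be finitely many independent fair signs.
\begin{itemize}
\item[(i)] If at least $k$ of the real numbers $a_i$ satisfy $|a_i|\ge y$, then $\Prob(|a_0+\sum s_ia_i|\le\Lambda y)\le C\Lambda/\sqrt k$ for all $a_0\in\R$ and $\Lambda\ge1$, with a universal constant $C$.
\item[(ii)] If a multilinear polynomial $P(s)$ of degree at most $k$ has a monomial of degree $k$ with coefficient $a$, then $\Prob(|P|\ge|a|)\ge2^{-k}$.
\end{itemize}
\end{lemma}

Part (i) is Erd\H{o}s's inequality \cite{Er}. For (ii), fix the signs that do not occur in the monomial. Then $a$ is an average of $\pm P$ over the $2^k$ remaining patterns, so one pattern has $|P|\ge|a|$.

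\section{Response of a single strand}\label{sec:strand}

From now on $\delta$ is small and fixed, $\eps$ tends to zero, and
\[
n_*=\lfloor\delta\log(1/\eps)\rfloor .
\]
We write $A\lesssim B$ if $A\le e^{Cn_*}B$ for all sufficiently small $\eps$, where $C$ is \emph{independent of $\delta$ and $\varphi$}. The threshold for $\eps$ may depend on both. Thus every fixed constant is $\lesssim1$, and so is $e^{\delta t}$ when $t=O(\log(1/\eps))$. All block lengths $n$ lie between a large constant and $n_*$, so that $\eps\le M_n^{-200}$. Let $\ell_n$ be the largest power of two below $M_n^{-31}$, and let $w_n=e^{-\delta n}\ell_n$.

\begin{definition}
A pair $(\nu,\nu^\eps)$ of finite signed measures is a \emph{strand} with parameters $(n,m,h_-,h_+)$, where $0<h_-\le h_+\le\ell_n^{\alpha+1}$, if there is an $n$-graph, called its \emph{floor}, at a point $z$ with $|z|\le e^{\delta n}$ such that:
\begin{itemize}
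\item[(S1)] both measures are supported in $B(z,2\ell_n)\cap\{|H|\le\ell_n^2\}$;
\item[(S2)] within $\{|x|\le w_n\}$, the measure $\nu^\eps$ vanishes on $\{H>h_++M_n^5\eps\}$, and the restriction of $\nu$ to $\{H>0\}$ is non-negative and carried by $\{h_-\le H\le h_+\}$;
\item[(S3)] this restriction dominates a sheaf of mass $m$ over $[-w_n,w_n]$ with slopes at most $M_n^{-3}$.
\end{itemize}
If the pair is placed at a cut, and $\Psi$ is the block from that cut to the end of step $0$, its \emph{response} is
\[
\Resp(\nu,\nu^\eps)=\int\varphi\circ\Psi\,d\nu-\int\varphi\circ\Psi^\eps\,d\nu^\eps .
\]
\end{definition}

Nothing is assumed about the sign of $\nu$ below the floor. We first show that good blocks map strands to strands.

\begin{lemma}\label{lem:prop}
Consider a strand with parameters $(n,m,h_-,h_+)$, and a block $\Phi$ of length $n$ that is good for $z$ and the tangent of the floor. Let $|n'-n|\le\tau n$, and let $z'$ be a point of the graph $\Gamma'$ of Lemma~\ref{lem:graph} with $|x'|\le aw_n/4$. Restrict $\Phi_*\nu$ and $\Phi^\eps_*\nu^\eps$ to $B(z',2\ell_{n'})$, or to a cell of mesh $\ell_{n'}$ whose core contains $z'$. The result is a strand at $z'$, whose floor coincides with $\Gamma'$ near $z'$, with parameters
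\begin{equation}\label{eq:param}
n',\qquad m'=\frac{m\,w_{n'}}{4e^{(\lambda_1+\delta)n}w_n},\qquad h'_\pm=e^{(\lambda_2\pm2\delta)n}h_\pm .
\end{equation}
Moreover, both supports lie in $\{|H|\le\ell_{n'}^2/2\}$, and (S2) holds with no restriction on $x$.
\end{lemma}

\begin{proof}
Let $M=M_n$. The ratios $M_{n'}/M$, $\ell_{n'}/\ell_n$ and $w_{n'}/w_n$ lie between $M^{-33\tau}$ and $M^{33\tau}$, and $33(\alpha+1)\tau<\vartheta/4$. In particular $h'_+\le\ell_{n'}^{\alpha+1}$, and $\ell_{n'}$ is much smaller than $aw_n$. By (B3), $|z'|\le e^{\delta n'}-1$.

Pass to the coordinates tangent to $\Gamma'$ at $z'$. The axes turn by at most $M^{-24}$, so heights near $z'$ change by a factor $1+o(1)$. Extend the curve beyond a neighbourhood of $z'$ to an $n'$-graph. By Lemma~\ref{lem:graph}, the bounds on the second derivative and on the slopes hold with $n'$ in place of $n$.

Let $\xi$ be a point in either support whose image lies in $B(z',2\ell_{n'})$. By (S1), (B1) and \eqref{eq:graph}, the image has height at most $2d\ell_n^2+2M\eps\le\ell_{n'}^2/4$ in absolute value. The second estimate in \eqref{eq:graph} forces $|x(\xi)|\le w_n$, so (S2) applies to $\xi$. The first estimate then gives (S2) for the image of $\nu$. For $\nu^\eps$ it bounds the new height by
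\[
2d(h_++M^5\eps)+2M\eps\le\tfrac12(h_+'+M_{n'}^5\eps).
\]
Finally, the curves of the sheaf are stretched by at most $2a$ and their images cover $|x'|\le aw_n/2$. This gives (S3).
\end{proof}

The main result of this section says that a strand of thickness about $\eps$ responds with a fraction $\sqrt\eps$ of its mass, with a probability that does not tend to zero.

\begin{proposition}\label{prop:fold}
There is $q=q(\delta)>0$, independent of $\varphi$, and for each small $\eps$ there is an integer $T$, with the following property. Consider a strand with $n=n_*$ and $\eps\lesssim h_-\le h_+\le\eps$, placed at a cut that is followed by exactly $T$ of the maps $g_k$ with $k\le0$. Then
\[
\Prob\big(|\Resp(\nu,\nu^\eps)|\gtrsim m\sqrt\eps\,\big)\ge q .
\]
\end{proposition}

\begin{proof}
The number $T$ is the total length of the stretches used in Steps 1--3. A large constant $n_0=n_0(\delta)$ is fixed in Step 3, and we write $\bar M=M_{n_0}$.

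\medskip\noindent\emph{Step 1: growth to a fixed size.}
Apply blocks whose lengths form the descending sequence from $n_*$ to $n_0$, the last one finishing at the end of a step. After each block, restrict to the ball about $z'=\Phi(z)$ as in Lemma~\ref{lem:prop}. Step 5 will show that the discarded parts do not matter. With probability at least $1/2$ all these blocks are good. We then obtain a strand with $n=n_0$, mass $\gtrsim m$, and $\eps\lesssim h_-\le h_+\le\eps$.

\medskip\noindent\emph{Step 2: bending.}
Choose $\xi_*$ with $b:=|\gamma(\xi_*)|>0$. Use coordinates at $\xi_*$ whose $y$-axis points along $-\gamma(\xi_*)$. We now choose, in this order, a small $\theta$, a large $\Theta$, a large $K$, and a small tolerance for $C^2$ closeness on the unit ball around the strand.

We require the next map $f_k$ to be close to the orientation-preserving affine map that reads $(x,y)\mapsto(\pm x,\theta y)$ from the coordinates of the strand to those at $\xi_*$. Heights are then multiplied by a factor between $\theta/2$ and $2\theta$. For small $\theta$, the new floor has second derivative at most $1$, and the perturbed measure lies at heights at most
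\[
2\theta(1+\bar M^5+2\|\gamma\|_\infty)\eps\le b\eps/4 .
\]
Near $\xi_*$, the following map $\id+\eps\gamma$ lowers it to heights at most $-b\eps/2$.

Next we require $\kappa G_{k+1}$ to be close to $(x,y)\mapsto(x,\Theta y-Kx^2)$, where the image is written in parallel coordinates centred at $0$. By Remark~\ref{rem:hom}, the two requirements hold with a probability bounded below independently of $\eps$ and of the strand. The image of the floor now contains a \emph{cap} $\mathcal C$ in the unit disc, given by
\[
y=p(x),\quad |x|\le1/K,\qquad -3K\le p''\le-K,\qquad |p'(0)|\le1/10 .
\]
We take $\Theta\ge16\bar M^5/b$. Near $\mathcal C$, with heights measured vertically from $\mathcal C$, we have:
\begin{itemize}
\item[(a)] the perturbed measure lies at heights at most $-4\bar M^5\eps$;
\item[(b)] above $\mathcal C$ the unperturbed measure is non-negative, and lies at heights between some $h\gtrsim\eps$ and a constant multiple of $\eps$;
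\item[(c)] its mass above the part of $\mathcal C$ over any interval of length $l$ is $\gtrsim ml$.
\end{itemize}
The vector $\zeta=\zeta_{k+1}$ translates this picture. It has not been used so far.

\medskip\noindent\emph{Step 3: stable curves.}
We use constants $C_1\ll C_2\ll C_3$, fixed in Step 5 independently of $\delta$. Let $\ell$ and $\ell'$ be powers of two within a factor $2$ of $e^{-C_1n_*}$ and $e^{-C_3n_*}$. Divide the factors after $g_{k+1}$ into blocks $\Phi_1,\dots,\Phi_J$ of lengths $n_1,\dots,n_J$ as follows. The first $I$ lengths form the descending sequence from $n_*$ to $n_0$ in reverse order, and the other $L=J-I$ equal $n_*$. With $t=\sum_{i=1}^Jn_i$, let $L$ be maximal such that
\begin{equation}\label{eq:t}
\eps e^{\lambda_1t}\le e^{-C_2n_*} .
\end{equation}
Then $L\le C/\delta$. For $I\le i<J$, the block $\Phi_i$ ends with a kick of mesh $\ell$. The block $\Phi_J$ contains $g_0$ and stops just before the kick of mesh $\ell'$. We call these $L+1$ kicks \emph{marked}.

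Let $e$ be an independent uniformly distributed unit vector, and put $Q=e^\perp\cdot(\Phi_J\circ\cdots\circ\Phi_1)$. This is a $C^2$ function without critical points. For $z_0$ in the unit disc, let $z_i=\Phi_i(z_{i-1})$. Pull $e$ back from $z_J$ to obtain a direction at each $z_i$. We define the upper side of the direction at $z_0$ by the $y$-axis of Step 2, and transport it forward. Call $z_0$ \emph{regular} if:
\begin{itemize}
\item[(F1)] all the $\Phi_i$ are good backwards for these directions;
\item[(F2)] the direction at $z_0$ has slope in $[-1/2,1/2]$;
\item[(F3)] for $I\le i<J$, the marked kick finds the orbit in the core of a cell $B_i$, and $s_{B_i}u$ makes an angle at most $\pi/3$ with the upper normal at $z_i$;
\item[(F4)] $|z_J|\le1/c_\varphi$ and $|\nabla\varphi(z_J)|\ge c_\varphi$.
\end{itemize}
By Remark~\ref{rem:hom}, the orbit lies in the $L$ cores with probability $0.64^L$. Given this event, these kicks have derivative equal to the identity along the orbit, and the vectors $s_{B_i}u$ are uniform and independent of all the directions. The direction at $z_0$ is uniform as well. Hence (F2) and (F3) hold with probability at least some $q_0(\delta)>0$ that does not depend on $n_0$.

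Fix $n_0$ so that (F1) fails with probability at most $q_0/4$. By \eqref{eq:confine} and the term $\zeta_0$, the laws of $z_J$ are tight and have uniformly bounded densities. So we can fix $c_\varphi>0$ such that (F4) fails with probability at most $q_0/4$. Every point of the unit disc is therefore regular with probability at least $q_0/2$.

For regular $z_0$, let $\Lambda_J$ be the line through $z_J$ with direction $e$. Applying Lemma~\ref{lem:graph} successively to the $\Phi_i^{-1}$ gives an $n_i$-graph $\Lambda_i$ at $z_i$, for $0\le i\le J$. Each arc $|x|\le M_{n_i}^{-20}$ of $\Lambda_i$ maps over the corresponding arc of $\Lambda_{i-1}$, because $20\tau<\vartheta$. Hence the arc $|x|\le\bar M^{-20}$ of $\Lambda_0$ lies in a level set of $Q$. If $K$ is large, this arc is a graph in the coordinates of Step 2, extends at least $2/K$ to either side of $z_0$, and has second derivative at most $K/2$.

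\medskip\noindent\emph{Step 4: a tangency.}
Fix the blocks $\Phi_i$ and $e$. Let $\sigma(z_0)$ be the slope of the level set of $Q$ at $z_0$. Where $|\sigma|<0.6$, define $X(z_0)$ by $p'(X)=\sigma$, and set
\[
Z(z_0)=z_0-\big(X,p(X)\big).
\]
Then $\mathcal C+Z(z_0)$ is tangent at $z_0$ to the level set. The map $Z$ is $C^1$, with Jacobian $1-(1,\sigma)\cdot\nabla\sigma/p''(X)$. The numerator is the second derivative of the level curve, so the Jacobian is at least $1/2$ at regular points.

Moreover, $Z$ is injective on regular points. Otherwise two level curves would lie above the same translate of $\mathcal C$, each touching it only at its own point of tangency. They would then cross, which is impossible for level curves of a function without critical points.

By the area formula, the image under $Z$ of the regular points has expected area at least $\pi q_0/4$. This image lies in $B(0,2)$, where the density of $\zeta$ is bounded below, and $\zeta$ is independent of it. Thus, with a probability bounded below, $\mathcal C+\zeta$ is tangent to $\Lambda_0$ at a regular point $z_0$. We assume this from now on. At horizontal distance $\Delta$ from $z_0$, the curve $\Lambda_0$ lies above the cap by an amount between $K\Delta^2/4$ and $2K\Delta^2$.

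\medskip\noindent\emph{Step 5: a large coefficient.}
Multiply each sign $s_B$ of the marked kicks by a variable $\sigma_B\in\{\pm1\}$. We call $\sigma_B=-1$ a \emph{flip}. Every orbit meets one cell of each marked kick. So $\Resp$ is a sum over sequences of cells, each term depending only on the variables of its own cells. It is therefore a multilinear polynomial of degree at most $L+1$. For a cell $B$ of the last marked kick, the coefficient of $\sigma_{B_I}\cdots\sigma_{B_{J-1}}\sigma_B$ is a signed average, over the $2^{L+1}$ patterns, of the contributions of the orbits that visit these cells.

Call an orbit \emph{tracked} if it visits $B_I,\dots,B_{J-1}$; it may be perturbed or not, and may have any pattern of flips. By (B1) and Step 2, a tracked orbit stays within a distance $\lesssim\ell+\eps$ of the orbit of $z_0$, from the initial cut to the end of $\Phi_J$. In Step 1, the orbit of $z_0$ runs on the floors, with $|x|\le w_n/2$. Fix $C_1$ so that the above distance is below $M_{n_*}^{-40}$. Then no tracked orbit was discarded in Step 1, properties (a) and (b) apply to tracked orbits, and \eqref{eq:graph} applies to each $\Phi_i^{-1}$ along them.

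Let $x_i,H_i$ be the abscissa and height of a tracked orbit relative to $\Lambda_i$. In the absence of perturbations and flips, \eqref{eq:graph} gives
\begin{equation}\label{eq:fwd}
H_i=A_iH_{i-1}\big(1+O(M_{n_i}^{-1})\big),\quad |\log A_i-\lambda_1n_i|\le\delta n_i,\qquad |x_i|\le|x_{i-1}|+M_{n_i}|H_i| .
\end{equation}
The perturbation changes $H_i$ by at most $2M_{n_i}\eps$. By (F3), a flip never raises $H_i$, and on the plateau it lowers $H_i$ by at least $\ell^\alpha/2$. There are three cases.

\emph{Perturbed orbits.} The cap lies below $\Lambda_0$, so (a) gives $H_0\le-M_{n_1}^5\eps$. Since $A_i\ge M_{n_i}^\vartheta$ and $n_{i+1}\le(1+2\tau)n_i$, induction gives $H_i\le-M_{n_{i+1}}^5\eps$ for $i<J$, and $H_J<0$.

\emph{Unperturbed orbits with $H_0\le0$.} These have $H_J\le0$.

\emph{Unperturbed orbits with $H_0>0$.} These start above the cap, where the measure is non-negative. By (b) and Step 4, they have $H_0\lesssim\eps$ and $|x_0|\lesssim\sqrt\eps$. Until the first flip, \eqref{eq:fwd} and \eqref{eq:t} give
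\[
|x_i|+H_i\lesssim\sqrt\eps+e^{-C_2n_*},
\]
with an implied constant independent of $C_2$. Fix $C_2$ so that, for small $\delta$, this bound is much smaller than $\ell^\alpha$. Then the first flip occurs on a plateau and makes the height negative, so $H_J<0$ if there is any flip. Without flips, the same estimate shows inductively that every point of the support near $z_0$ with $H_0>0$ is tracked.

Consequently, if $B$ is near $z_J$ and contained in $\{H_J>0\}$, only unperturbed orbits without flips reach $B$, and they carry a non-negative measure $\omega$.

Consider the \emph{tip}, namely the mass above the cap with $|\Delta|\le\sqrt{h/(4K)}$. It has $H_0\ge h/4$, and by (c) it has mass $\gtrsim m\sqrt\eps$. By \eqref{eq:fwd} and the maximality of $L$, its image has $H_J\gtrsim e^{-C_2n_*}$. Fix $C_3$ so that every cell of mesh $\ell'$ meeting this image lies in $\{H_J>0\}$.

The grid of the last marked kick is independent of all choices made so far. By Markov's inequality, at least half of the tip lands on plateaus with probability at least $0.62$. With probability at least $0.9$, we have $|u\cdot\nabla\varphi(z_J)|\ge c_\varphi/10$. If both occur, some cell $B$ receives on its plateau a fraction at least $c\ell'^2$ of the tip. Let $\tilde\varphi$ be the composition of $\varphi$ with the remaining kicks, which tend to the identity in $C^1$ as $\eps\to0$. Up to sign, the coefficient for this cell equals
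\[
2^{-L-1}\int_B\Big[\tilde\varphi(\xi+\ell'^\alpha\chi_B(\xi)u)-\tilde\varphi(\xi-\ell'^\alpha\chi_B(\xi)u)\Big]\,d\omega(\xi).
\]
For small $\eps$, the integrand has a constant sign, and its absolute value is at least $c_\varphi\ell'^\alpha/10$ on the plateau. So the coefficient is $\gtrsim m\sqrt\eps$ in absolute value.

We have found such a coefficient with a probability bounded below in terms of $\delta$ only. Now let the $\sigma_B$ be independent fair signs. This does not change the law of $\Resp$, and Lemma~\ref{lem:LO}(ii) completes the proof, since $L\le C/\delta$.
\end{proof}

\section{Non-differentiability of sample measures}\label{sec:main}

We now pass from one strand to the whole sample measure. The first step is to write the response of a strand as a random-sign sum of responses of many thinner strands.

\begin{lemma}\label{lem:split}
Consider a strand with parameters $(n,m,h_-,h_+)$, and let $n\le n'\le(1+\tau)n$. Suppose the strand is followed by a block $\Phi$ of length $n$ and then by a kick $E$ of mesh $\ell_{n'}$. Then
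\[
\Resp(\nu,\nu^\eps)=\Resp_0+\sum_Bs_B\Resp_B ,
\]
where $\Resp_0$ and the $\Resp_B$ do not depend on the signs of $E$. There is an event of probability at least $1-e^{-cn}$, determined by $\Phi$ and the grid of $E$, on which the following holds. For at least
\[
N=e^{(\lambda_1-\delta)n}\,\frac{w_n}{8\ell_{n'}}
\]
cells, $\pm\Resp_B$ is the response of a strand placed after $E$. This strand is determined by $\Phi$ and the grid, and has parameters $(n',m'/2,h_-',h_+')$, with $m'$ and $h'_\pm$ as in \eqref{eq:param}.
\end{lemma}

\begin{proof}
Write $E^\pm$ for the kick on $B$ with sign $\pm$. By linearity the decomposition holds, and $\Resp_B$ is the response of the pair obtained by applying $\frac12(E^+_*-E^-_*)$ to the restrictions of $\Phi_*\nu$ and $\Phi^\eps_*\nu^\eps$ to $B$.

Assume that $\Phi$ is good, and that both axes of the grid make an angle at least $e^{-\delta n}$ with the tangent of $\Gamma'$. This has the stated probability. The arc $|x'|\le aw_n/4$ of $\Gamma'$ turns by at most $M_n^{-24}$, and crosses a large number of grid lines in both directions. At least half of it therefore lies in cores. Each cell contains a length at most $2\ell_{n'}$ of it, so it meets at least $N$ cores.

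For such a cell, choose a point $z'$ of the arc in the core and apply Lemma~\ref{lem:prop}. On the plateau, $E^\pm$ are the translations by $\pm\ell_{n'}^\alpha u$. Replacing $\Resp_B$ by $-\Resp_B$ if necessary, we may assume that $E^+$ moves upward. Take the translate of the floor by $\ell_{n'}^\alpha u$ as the new floor. Then (S1) holds because $\alpha\ge3$.

All mass that ends up in $\{|x|\le w_{n'}\}$ comes from the plateau. There, the image under $E^+$ satisfies (S2) and (S3). The image under $E^-$ is lower by at least $\ell_{n'}^\alpha e^{-\delta n}$, which exceeds $h_+'$. So the $E^-$ image of the unperturbed measure lies below the new floor, and that of the perturbed measure respects the bound in (S2). The difference is thus a strand.
\end{proof}

\begin{proposition}\label{prop:prob}
There is a constant $C$ such that, for each small $\delta$, there is $q_1(\delta)>0$, independent of $\varphi$, with
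\[
\Prob\big(|\mu_0^\eps(\varphi)-\mu_0(\varphi)|\ge\eps^{D/2+C\delta}\big)\ge q_1\qquad\text{for all sufficiently small }\eps .
\]
\end{proposition}

\begin{proof}
Let $q$ be given by Proposition~\ref{prop:fold}, and let $n_1$ be a large constant depending on $\delta$ and $q$.

We first create a strand. Suppose that the event of Lemma~\ref{lem:srb} holds at time $k-1$. Put $\ell=\ell_{n_1}$, $h=\ell^{\alpha+1}/4$ and $r'=2r+1$. Require $f_k$ to be sufficiently $C^1$-close on $B(0,r+1)$ to the orientation-preserving affine map
\[
(x,y)\mapsto(\ell x/r',\;2h+hy/r'),
\]
from the coordinates of that lemma to orthonormal coordinates centred at $0$. If $n_1$ is so large that $e^{-\delta n_1}\le w/(2r')$, then $(\mu_k,\mu_k^\eps)$ is a strand. Its floor is the $x$-axis and its parameters are $(n_1,m_1,h/2,4h)$, with $m_1>0$ independent of $\eps$. By Remark~\ref{rem:hom}, this happens with a probability bounded below independently of $k$ and $\eps$. The response of this strand is $\mu_0(\varphi)-\mu_0^\eps(\varphi)$.

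Let $n_{i+1}=\min(\lfloor(1+\tau)n_i\rfloor,n_*)$. Define $m_i$, $h_{\pm,i}$ and $N_i$ recursively by Lemma~\ref{lem:split}. Let $I$ be the first index with $n_I=n_*$ and $h_{+,I}\le\eps$, and put $s=n_1+\dots+n_{I-1}$. Then $I=O(\log n_*+1/\delta)$ and $s=|\lambda_2|^{-1}\log(1/\eps)+O(n_*)$. The products defining the parameters telescope, and give
\begin{equation}\label{eq:prod}
h_{-,I}\gtrsim\eps,\qquad m_I\gtrsim e^{-\lambda_1s},\qquad\prod_{i<I}N_i\gtrsim e^{\lambda_1s},\qquad N_i\ge e^{\lambda_1n_i/2}.
\end{equation}
Choose $k=-(s+T)$, so that Proposition~\ref{prop:fold} applies at stage $I$. Let $y_I\gtrsim m_I\sqrt\eps$ be the lower bound it provides. For $i<I$, set
\[
\pi_i=e^{-\delta n_i},\qquad k_i=\pi_iqN_i/2,\qquad y_i=\pi_i\sqrt{k_i}\;y_{i+1}.
\]
For large $n_1$ we have $\pi_i\sqrt{k_i}\ge1$. Let $p_i$ be the infimum of $\Prob(|\Resp|\ge y_i)$ over all strands with the parameters of stage $i$, placed at the corresponding cut. Then $p_I\ge q$.

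Suppose that $p_{i+1}\ge q/2$, and condition on the block and the grid in the event of Lemma~\ref{lem:split}. Each of $\lceil N_i\rceil$ cells satisfies $|\Resp_B|\ge y_{i+1}$ with probability at least $p_{i+1}$. These events need not be independent. Still, the fraction of cells for which they occur has mean at least $p_{i+1}$. Hence at least $k_i$ of them occur with probability at least
\[
p_{i+1}-\pi_iq/2\ge(1-\pi_i)p_{i+1}.
\]
The signs $s_B$ are independent of all the $\Resp_B$ and of $\Resp_0$, so Lemma~\ref{lem:LO}(i) yields
\[
p_i\ge(1-e^{-cn_i})(1-\pi_i)(1-C\pi_i)\,p_{i+1}.
\]
The $n_i$ are distinct, apart from $O(1/\delta)$ of them that equal $n_*$. For large $n_1$ and small $\eps$, the product of all these factors is thus at least $1/2$. By downward induction, $p_1\ge q/2$. Finally, \eqref{eq:prod} gives
\[
y_1\gtrsim e^{\lambda_1s/2}\,e^{-\lambda_1s}\sqrt\eps\gtrsim\eps^{\lambda_1/(2|\lambda_2|)+1/2}=\eps^{D/2},
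\]
and $e^{-Cn_*}\ge\eps^{C\delta}$.
\end{proof}

Because $q_1$ does not depend on the observable, a zero--one argument turns this into an almost sure statement.

\begin{theorem}\label{thm:main}
Let Assumption~\ref{ass} hold, and let $D=1+\lambda_1/|\lambda_2|\in(1,2)$. Let $\gamma\not\equiv0$ be a bounded $C^1$ vector field with bounded derivative, and let $\varphi\in C^1(\R^2)$ have $\nabla\varphi\ne0$ almost everywhere. For every sequence $\eps_i\downarrow0$, almost surely
\[
\limsup_{i\to\infty}\frac{|\mu_0^{\eps_i}(\varphi)-\mu_0(\varphi)|}{\eps_i^{\beta}}=\infty\qquad\text{for all }\beta>D/2 .
\]
In particular, $\eps\mapsto\mu_0^\eps(\varphi)$ is almost surely not differentiable at $0$.
\end{theorem}

\begin{proof}
It suffices to treat a fixed $\beta\in(D/2,1)$. Let $\mathcal E(\varphi)$ be the event in question, and choose $\delta$ with $D/2+C\delta<\beta$. By Proposition~\ref{prop:prob} and Fatou's lemma, $\Prob(\mathcal E(\varphi))\ge q_1$ for every admissible $\varphi$.

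Let $\mathcal F_n$ be generated by steps $-n+1,\dots,0$, and put $\varphi_n=\varphi\circ f_0\circ\cdots\circ f_{-n+1}$. This is again an admissible observable. All the $\mu_{-n}^{\eps_i}$ are supported in one random compact set, so
\[
\mu_0^{\eps_i}(\varphi)-\mu_0(\varphi)=\mu_{-n}^{\eps_i}(\varphi_n)-\mu_{-n}(\varphi_n)+O(\eps_i),
\]
with a finite random constant. Since $\beta<1$, the last term does not affect $\mathcal E(\varphi)$. The measures at time $-n$ are independent of $\mathcal F_n$ and have the same joint law as those at time $0$. Therefore $\Prob(\mathcal E(\varphi)\mid\mathcal F_n)\ge q_1$ for all $n$. By L\'evy's zero--one law, these conditional probabilities converge to the indicator of $\mathcal E(\varphi)$, which must then equal $1$ almost surely.
\end{proof}

\section{Consequences for random attractors}\label{sec:cons}

\paragraph{Every dimension between one and two occurs.}
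Start with the random shear $\xi\mapsto\xi+\sin(v\cdot\xi+\phi)v^\perp$, where the unit vector $v$ and the phase $\phi$ are uniform. It satisfies (A1) and (A2) and preserves area. For a matrix $A$ with singular values $s_1,s_2$, the average of $\log|Ae|$ over the circle is $\log\frac{s_1+s_2}2$. So the shear has a positive stretching exponent.

To obtain (A3), take a sequence $\psi_i$ of smooth, compactly supported diffeomorphisms in which each member of a countable dense set occurs infinitely often. Such a set exists by the extension theorem of \cite{Pa}. Extend $\psi_i-\id$ periodically, with a period that is larger than its support and tends to infinity with $i$. Conjugate the result by a uniform rotation and a uniform translation modulo the period. Let $G_0$ be the $i$-th such map with probability $\eta\varpi_i$, and the random shear otherwise. Here $\eta>0$ is small, and the weights $\varpi_i>0$ sum to one and decay so fast that (A2) holds.

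Then $\lambda_1=\log\kappa+A_1$ and $\lambda_2=\log\kappa+A_2$, where $A_1,A_2$ do not depend on $\kappa$. As $\eta\to0$ and $j_0\to\infty$, the number $A_1$ tends to the exponent of the shear and $A_1+A_2\to0$. By varying $\kappa$, we obtain (A4) with any prescribed value of $\lambda_1/|\lambda_2|$ in $(0,1)$. Hence Theorem~\ref{thm:main} applies at every stable dimension in $(0,1)$, in particular above $1/2$. Since $\alpha$ is arbitrary, the maps can be of class $C^r$ for any finite $r$.

\paragraph{Response curves have unbounded variation.}
Let $\gamma\equiv v\neq0$ be constant, so that $f_k^\eps$ is defined for all real $\eps$. Let $F(\eps)=\mu_0^\eps(\varphi)$, taken jointly measurable in $\eps$ and the noise. Fix $\eps_0$ and put $z=\eps_0v/(1-\kappa)$. Then
\[
f_k^{\eps_0}(\xi+\kappa z)-\kappa z=f_k(\xi+z)-\kappa z ,
\]
and by homogeneity this random map has the same law as $f_k$. So Theorem~\ref{thm:main} holds at every base point $\eps_0$. By Fubini's theorem, almost surely the difference quotients $(F(\eps_0+\eps_i)-F(\eps_0))/\eps_i$ are unbounded for Lebesgue almost every $\eps_0$. Functions of bounded variation are differentiable almost everywhere. Hence, almost surely, there is no interval on which $F$ agrees almost everywhere with such a function. This applies, for example, to each coordinate of the centre of mass of the attractor.

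\appendix
\section{Proofs of the auxiliary results}

\begin{proof}[Proof of Lemma~\ref{lem:ld}]
The incomplete steps at the two ends of a block change $a$, $d$ and the derivative bounds by bounded factors. By the chain rule, the derivatives in (B1) and the quotient $|\Phi^\eps-\Phi|/\eps$ are at most $Cn\prod_k(CN_k)^3$. Since $\log N_k$ has an exponential moment, Cram\'er's inequality gives (B1) for a large $C_0$ that does not depend on $\delta$.

By Remark~\ref{rem:hom}, up to bounded errors, $\log a$ and $\log(ad)$ are sums of $n$ i.i.d.\ variables with exponential moments and with means $\lambda_1$ and $\lambda_1+\lambda_2$. This gives (B2). Condition (B3) follows from \eqref{eq:confine}, from $\kappa e^\delta<1$, and from Markov's inequality for a small power of $\sum_i\kappa^ib_{-i}$.

For the backward statement, the one-step matrices $A$ along the orbit are independent and invariant in law under conjugation by rotations. We have $|A^{-1}e|=|A^\top e^\perp|/\det A$, and the circle averages of $\log|Ae|$ and $\log|A^\top e|$ agree. Hence $\E\log|A^{-1}e|=-\lambda_2$, and the same argument applies.
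\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:graph}]
Take the $x'$-axis along $D\Phi(z)e$, and orient the $y'$-axis so that
\[
D\Phi(z)=\begin{pmatrix}a&b\\0&d\end{pmatrix},\qquad M^{-1}\le d,\quad a,|b|\le M .
\]
At distance $r$ from $z$, the derivative differs from this matrix by $O(Mr)$. On the arc $|x|\le M^{-20}$ we have $|p'|\le M^{-15}$. So the image $\psi(x)=\Phi(x,p(x))$ satisfies $\psi'=(a,0)+O(M^{-14})$. It is therefore a graph $y'=\tilde p(x')$ over the stated range, with the stated slope and stretching. Furthermore,
\[
|\tilde p''|=\frac{|\psi'\times\psi''|}{|\psi_1'|^3}\le\frac{|\det D\Phi|\,|p''|+O(M^2)}{|\psi_1'|^3}\le\frac{2dM^5}{a^2}+O(M^2)\le M^{5-\vartheta}.
\]
Extend $\tilde p$ to $\R$ with the same bound.

The ball $B(z,2M^{-30})$ is mapped into $B(\Phi(z),2M^{-29})$, where $\tilde p'=O(M^{-24})$. On the first ball we thus have
\[
\partial_y(H'\circ\Phi)=d+O(M^{-23}),\qquad|\partial_y(x'\circ\Phi)|\le M,
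\]
and $H'\circ\Phi$ vanishes on $\Gamma$. Integrating along the vertical segment from $\Gamma$ to $\xi$ gives \eqref{eq:graph}. Finally, a vector $(1,\sigma)$ with $|\sigma|\le M^{-3}$, based in $B(z,M^{-30})$, is mapped to $(a+O(M^{-2}),\,d\sigma+O(M^{-29}))$. This proves the last assertion.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:srb}]
Fix an admissible $\delta$ and a large $n_0$. For large $n$, let $\Psi_n$ be the composition of consecutive blocks whose lengths form the descending sequence from $n$ to $n_0$, finishing at the end of step $k$. Call a point $\xi$ of the unit square good if all these blocks are good along its orbit, starting from the horizontal direction. Each point is good with probability at least $1/2$. So the good points have area at least $1/4$ with probability at least $1/3$.

For a good point, apply Lemma~\ref{lem:graph} successively, starting from the horizontal line through it. As $20\tau<\vartheta$, there is a short horizontal interval $I_\xi\ni\xi$ that $\Psi_n$ maps onto the arc $|x|\le M_{n_0}^{-20}$ of an $n_0$-graph. By (B3), this graph is centred in a fixed ball. The errors $O(M^{-1})$ in the stretching are summable, so the distortion on $I_\xi$ is at most $2$.

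On each horizontal line, Vitali's covering lemma selects disjoint intervals $I_\xi$ whose total length is at least a fixed fraction of the measure of the good points. The density of $\rho^0$ is bounded below near the unit square. By Fubini's theorem, with probability at least $1/3$, the measure $(\Psi_n)_*\rho^0$ therefore dominates a mixture of uniform measures on such arcs, with a total mass bounded below independently of $n$.

By Fatou's lemma, this happens for infinitely many $n$ with probability at least $1/3$. The family of arcs is relatively compact in $C^1$, so the domination passes to the weak limit $\mu_k$. Divide the limiting arcs into finitely many classes with nearly the same centre and direction. One class carries a fixed fraction of the mass, and it gives the required sheaf in common coordinates. Finally, choose $r$ larger than the radius of the fixed ball and so large that $\Prob(\sum_i\kappa^ib_{k-i}\ge r)\le1/12$.
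\end{proof}

\end{document}
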